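\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hb}{H^2_b}
\newcommand{\EH}{EH^2_b}
\newcommand{\U}{\mathfrak U}
\newcommand{\h}{\hookrightarrow_h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bd}{\partial_F}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\gen{\langle}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Av}{Av}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
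\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\newtheorem{alphproblem}[alphthm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The isometry type of second bounded cohomology]{On quasimorphisms, quotients, and the isometry type of the second bounded cohomology of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to linear isometry, the second bounded cohomology of every countable acylindrically hyperbolic group, as well as its space of homogeneous quasimorphisms modulo homomorphisms. The answer does not depend on the group: it is the unique dual of a separable Banach space that contains every such dual as an $\ell^1$-summand. The proof rests on a structure theorem for arbitrary groups: for every normal subgroup $N\lhd G$, the space $\Hb(G)$ is canonically the $\ell^1$-sum of $\Hb(G/N)$ and $\Hb(N)^G$.
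\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to identify the Banach space formed by the quasimorphisms of an acylindrically hyperbolic group, and to show how second bounded cohomology, together with its norm, decomposes along normal subgroups.

For a group $G$, write $Q_h(G)$ for the space of \emph{homogeneous quasimorphisms}. These are the maps $q\colon G\to\R$ that are homomorphisms on cyclic subgroups and have finite \emph{defect}
\[
D(q)\coloneqq\sup_{g,h\in G}\abs{q(g)+q(h)-q(gh)}.
\]
The defect is a complete norm on $Q_h(G)/\Hom(G,\R)$. By Bavard duality \cite{Ba,Ca}, it is dual to stable commutator length. The coboundary identifies this quotient with the kernel $\EH(G)$ of the comparison map $\Hb(G)\to H^2(G)$. Here cohomology has trivial real coefficients, and $\Hb(G)$ is a Banach space for the \emph{Gromov norm}, the infimum of the supremum norms of the cocycles in a class.

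When $G$ is acylindrically hyperbolic, these spaces are infinite-dimensional \cite{Br,BF,HO}. They also see a good deal of $G$: Minasyan, Sisto and Vigolo \cite{MSV} proved that if $G$ has no non-trivial finite normal subgroups, then the isometric action of $\Out(G)$ on $Q_h(G)/\Hom(G,\R)$ is faithful. One would therefore like to know what this space is.

\begin{alphproblem}\label{prob:intro}
Given an acylindrically hyperbolic group $G$, which Banach spaces are $\Hb(G)$ and $Q_h(G)/\Hom(G,\R)$? What do their norms remember about $G$?
\end{alphproblem}

There are several results on isometric \emph{embeddings} into these spaces, notably those of Rolli for free products \cite{Ro}, of Bucher, Burger, Frigerio, Iozzi, Pagliantini and Pozzetti for graphs of groups \cite{BBFIPP}, and of Monod and Zhou for epimorphisms \cite{MZ}. To our knowledge, however, it was not known even whether $\Hb(F_2)$ and $\Hb(F_3)$ are isometric.

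Our main result solves Problem~\ref{prob:intro} for all countable groups in the class. A subspace $E_1$ of a Banach space $E$ is an \emph{$\ell^1$-summand} if it has a complement $E_2$ with $\norm{x_1+x_2}=\norm{x_1}+\norm{x_2}$ for all $x_i\in E_i$. We then write $E=E_1\oplus_1E_2$. Up to linear isometry, there is exactly one dual of a separable Banach space that contains the dual of every separable Banach space as an $\ell^1$-summand. We denote it by $\U$. An explicit model, involving no groups, is given in Subsection~\ref{sub:universal}.

\begin{alphthm}\label{thm:main}
Let $G$ be a countable acylindrically hyperbolic group or, more generally, a countable group with an acylindrically hyperbolic quotient. Then both of the following spaces are linearly isometric to $\U$:
\begin{itemize}
\item[(i)] $\Hb(G)$ with the Gromov norm,
\item[(ii)] $Q_h(G)/\Hom(G,\R)$ with the defect norm.
\end{itemize}
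\end{alphthm}

Thus non-abelian countable free groups, hyperbolic surface groups, infinite hyperbolic groups with property (T), mapping class groups of closed orientable surfaces of positive genus, and the groups $\Out(F_n)$, $n\ge2$, all have isometric second bounded cohomology.

Theorem~\ref{thm:main} follows from two results of independent interest. The first holds for all groups.

\begin{alphthm}\label{thm:split}
Let $N$ be a normal subgroup of a group $G$, and let $p\colon G\to G/N$ be the quotient map. Every $G$-invariant class $\omega\in\Hb(N)$ has a unique extension $\hat\omega\in\Hb(G)$ of the same norm. Moreover,
\[
\Hb(G/N)\oplus_1\Hb(N)^G\longrightarrow\Hb(G),\qquad(\xi,\omega)\longmapsto p^*\xi+\hat\omega,
\]
is a linear isometric isomorphism.
\end{alphthm}

The closest earlier result is the recent theorem of Monod and Zhou \cite[Theorem 3.1]{MZ} that $p^*$ has a non-canonical left inverse of norm one in every degree. Combined with the exact sequence \cite[Theorem 12.4.2]{Mo}, it shows that invariant classes extend and that $\Hb(G)$ is isomorphic to the direct sum above. What is new in Theorem~\ref{thm:split} is that the extension preserves the norm, that it is canonical, and that the norms add. Our proof does not use \cite{MZ}.

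By Theorem~\ref{thm:split}, each quotient of $G$ contributes an $\ell^1$-summand to $\Hb(G)$. The second result says that an acylindrically hyperbolic group has all the quotients that could be needed.

\begin{alphthm}\label{thm:quotient}
Let $G$ be a countable acylindrically hyperbolic group and let $B$ be a separable Banach space. Then $G$ has a finitely generated perfect quotient $\Gamma$ such that $H^2(\Gamma)=0$ and $\Hb(\Gamma)$ is linearly isometric to $B^*$.
\end{alphthm}

Returning to automorphisms, Theorem~\ref{thm:main} shows that the action studied in \cite{MSV} accounts for very few of the symmetries of the defect norm.

\begin{alphcor}\label{cor:isom}
For a countable acylindrically hyperbolic group $G$, the linear isometry group of $Q_h(G)/\Hom(G,\R)$ is independent of $G$, up to isomorphism. It contains the linear isometry group of the dual of every separable Banach space, and the image of $\Out(G)$ in it has uncountable index.
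\end{alphcor}

\begin{remark}
Dividing a group by its centre does not change its bounded cohomology. So Theorem~\ref{thm:split}, applied to $\Inn(G)\lhd\Aut(G)$, gives
\[
\Hb(\Aut(G))=\Hb(\Out(G))\oplus_1\Hb(G)^{\Aut(G)}\quad\text{for every group }G.
\]
\end{remark}

Theorem~\ref{thm:split} also gives a sharp result on the extension problem for invariant quasimorphisms, for which see \cite{KKMMM}. Denote by $\scl_{G,N}$ the stable word length on $[G,N]$ with respect to the commutators $[g,n]$, where $g\in G$ and $n\in N$.

\begin{alphcor}\label{cor:scl}
Suppose that $H^2(G)=0$ (for instance, $G$ is free), and let $N\lhd G$. After adding a $G$-invariant homomorphism, every $G$-invariant $q\in Q_h(N)$ extends to a homogeneous quasimorphism of $G$ with the same defect. Consequently, $\scl_{G,N}=\scl_G$ on $[G,N]$.
\end{alphcor}

\subsection*{Idea of the proof and structure of the paper}
Section~\ref{sec:prelim} collects the tools that we use. In Section~\ref{sec:split} we prove Theorem~\ref{thm:split}. We represent a class of $N$ by a canonical cocycle of minimal norm on the Furstenberg boundary of $N$. Being canonical, the cocycle is $G$-invariant whenever the class is. The norms add because $N$ can contract its own boundary without moving that of $G/N$.

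For Theorem~\ref{thm:quotient} we build a chain of quotients of $G$, in the manner of Osin \cite{O3} and Hull \cite{Hu}, and carry along a $B$-valued quasimorphism of defect at most $1$. Since we want an isometry, no step may lose a constant factor in the defect. Section~\ref{sec:sc} shows that a quasimorphism can be pushed to a small cancellation quotient with arbitrarily small loss. Section~\ref{sec:enlarge} shows that commutator lengths can be lowered, and classes in $H_2$ killed, with no loss at all. In Section~\ref{sec:proof} we alternate these operations, so that in the limit every bounded class is a coordinate of the $B$-valued one, and we deduce Theorem~\ref{thm:main}. The last section raises two questions.

\section{Preliminaries}\label{sec:prelim}

All normed spaces are real, and all isometries between them are linear.

\subsection{Quasimorphisms}\label{sub:qm}
The defect of a map $\psi$ from $G$ to a normed space $V$ is defined as in the scalar case. We call $\psi$ \emph{odd} if $\psi(g^{-1})=-\psi(g)$, and we write $\psi(x,y)\coloneqq\psi(x^{-1}y)$. In this way odd maps correspond to $G$-invariant antisymmetric functions on $G\times G$, and
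\[
D(\psi)=\sup_{x,y,z}\norm{\psi(x,y)+\psi(y,z)+\psi(z,x)}.
\]
The sum of $\psi$ around an $n$-gon has norm at most $(n-2)D(\psi)$. If $V$ is complete, the \emph{homogenization} $\psi^h(g)=\lim\psi(g^n)/n$ lies within $D(\psi)$ of $\psi$.

We use the coboundary $\delta q(g,h)=q(g)+q(h)-q(gh)$. The subspace $\delta\ell^\infty(G)$ of $\ell^\infty(G^2)$ is norm closed \cite{MM}, hence weak-$*$ closed by the closed range theorem. So $\Hb(G)$ is isometrically a weak-$*$ closed subspace of the dual of the space of $\ell^1$ $2$-cycles. The same holds for $\EH(G)$, which is the annihilator of the finite cycles in $\Hb(G)$. In particular, \emph{if $G$ is countable then $\Hb(G)$ and $\EH(G)$ are duals of separable Banach spaces}.

The next lemma comes from the counting argument behind Bavard duality. For split quasimorphisms the equality appears in \cite{Ro}.

\begin{lemma}\label{lem:defect}
For every $q\in Q_h(G)$ we have $D(q)=2\norm{[\delta q]}$. Moreover, $q$ is at bounded distance from an odd quasimorphism of defect $D(q)/2$.
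\end{lemma}

\begin{proof}
The inequality $D(q)\le2\norm{[\delta q]}$ is \cite[Lemma 2.58]{Ca}. For the converse we must show that $\abs{\delta q(z)}\le D(q)/2$ for every $\ell^1$-cycle $z$ with $\norm z_1\le1$. Given $\varepsilon>0$, the cycle $z$ is a limit of finite rational chains $z'$ with $\norm{z'}_1\le1$ and $\norm{\partial z'}_1\le\varepsilon$. Choose $n\ge1$ with $nz'$ integral. Glue the triangles of $nz'$ along cancelling pairs of edges to obtain a compact oriented surface, mapping to $K(G,1)$, with at most $\varepsilon n$ free edges.

A component with $T$ triangles and $E$ free edges has $-\chi\le(T+E)/2$. The sum of $q$ over its boundary loops vanishes if $\chi\ge0$. Otherwise, a pants decomposition bounds its absolute value by $-\chi D(q)$. This sum differs by at most $ED(q)$ from the signed sum of $q$ over the free edges. Hence $\abs{\delta q(z')}=\abs{q(\partial z')}\le(1+3\varepsilon)D(q)/2$, which proves the equality. The infimum defining $\norm{[\delta q]}$ is attained by weak-$*$ compactness, and taking the odd part of a quasimorphism does not increase its defect.
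\end{proof}

We will twice average over cosets of a cyclic subgroup $C\leqslant G$. An invariant mean on $C$ translates to a mean on each left coset of $C$. Let $f$ be a bounded function, with values in a finite-dimensional normed space, of finitely many variables $p_e\in e$, indexed by distinct cosets $e$. Define $\Av f$ to be the average, over all orderings of the variables, of the iterated means of $f$. The operation $\Av$ is linear and $G$-invariant, it satisfies $\norm{\Av f}\le\sup\norm f$, and it is unaffected by adding variables on which $f$ does not depend.

\subsection{The space $\U$}\label{sub:universal}
Let $\mathcal N$ be the set of seminorms $\nu\le\norm{\cdot}_1$ on $\ell^1$. It is compact and metrizable for pointwise convergence. Let $\mathfrak X$ be the Hausdorff completion of $C(\mathcal N,\ell^1)$ for the seminorm
\[
\norm u\coloneqq\sup_{\nu\in\mathcal N}\nu(u(\nu)).
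\]
Then $\mathfrak X$ is separable, and we set $\U\coloneqq\mathfrak X^*$. The following lemma makes $\U$ an isometric counterpart of Johnson's complementably universal dual space \cite{Jo}.

\begin{lemma}\label{lem:universal}
The dual of every separable Banach space is isometric to an $\ell^1$-summand of $\U$. Any dual of a separable Banach space that shares this property with $\U$ is isometric to $\U$.
\end{lemma}

\begin{proof}
A separable Banach space $B$ is a quotient of $\ell^1$, so it is the Hausdorff completion of $(\ell^1,\nu_0)$ for some $\nu_0\in\mathcal N$. Choose continuous functions $h_n\colon\mathcal N\to[0,1]$ with $h_n(\nu_0)=1$ and with supports shrinking to $\nu_0$. Since $\nu\mapsto\nu(u(\nu))$ is continuous, $\norm{h_nu}\to\nu_0(u(\nu_0))$. Hence evaluation at $\nu_0$ embeds $B^*$ isometrically in $\U$. For the same reason, the formula $(P\lambda)(u)=\lim\lambda(h_nu)$, with the limit taken along a free ultrafilter, defines a projection of $\U$ onto $B^*$. If $u,u'$ lie in the unit ball, then so does $h_nu+(1-h_n)u'$. Therefore $\norm{P\lambda}+\norm{\lambda-P\lambda}\le\norm\lambda$, and $B^*$ is an $\ell^1$-summand.

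Uniqueness is a Cantor--Bernstein argument. Suppose that each of the Banach spaces $E,E'$ is isometric to an $\ell^1$-summand of the other. Then there is an isometric embedding $J\colon E\to E$ such that $E=E_1\oplus_1E_2\oplus_1JE$ and $E'\cong E_2\oplus_1JE$. Iterate this decomposition. The components of a vector in the spaces $J^kE_1$ and $J^kE_2$ have summable norms, so the remainders converge to a vector in $E_\infty\coloneqq\bigcap_kJ^kE$. Thus $E\cong\ell^1(E_1)\oplus_1\ell^1(E_2)\oplus_1E_\infty$. The space $E'$ is obtained by omitting one copy of $E_1$, so $E'\cong E$.
\end{proof}

\subsection{Acylindrically hyperbolic groups}
We follow \cite{DGO} for hyperbolically embedded subgroups and the notation $\h$. Relative hyperbolicity enters through the following facts.
\begin{enumerate}[(R1)]
\item If $M$ is hyperbolic relative to $\Gamma$, then $\Gamma\h M$, the subgroup $\Gamma$ is almost malnormal, and every finite hyperbolically embedded family in $\Gamma$ is hyperbolically embedded in $M$ \cite[Propositions 4.28, 4.33, 4.35]{DGO}. Every odd quasimorphism from $\Gamma$ to a finite-dimensional space extends to an odd quasimorphism of $M$, possibly of larger defect \cite[Theorem 4.2]{HO}.
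\item Let $C$ be finitely generated. If $P$ is hyperbolic relative to $C$ and $C$ embeds in $\Gamma$, then $\Gamma*_CP$ is hyperbolic relative to $\Gamma$. If $P$ is hyperbolic relative to $\mathcal P\sqcup\{C\}$, then an HNN extension of $P$ conjugating $C$ into a member of $\mathcal P$ is hyperbolic relative to $\mathcal P$ \cite{O1}.
\item If $P$ is hyperbolic relative to $H$, then there is a finite set $\mathcal F\subseteq H\smallsetminus\{1\}$ with the following property. For every $N\lhd H$ disjoint from $\mathcal F$, the group $H/N$ embeds in $P/\ncl N$, and the latter is hyperbolic relative to it \cite[Theorem 1.1]{O2}.
\end{enumerate}

\begin{definition}
A \emph{marking} of a group $M$ is a pair $(a,b)$ of elements of infinite order such that $\{\gen a,\gen b\}\h M$.
\end{definition}

\begin{lemma}\label{lem:start}
Every countable acylindrically hyperbolic group $G$ has a finitely generated perfect quotient that admits a marking.
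\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{MO}, $G$ and the perfect group $A_5*A_5$ have a common finitely generated acylindrically hyperbolic quotient. Divide it by its maximal finite normal subgroup. The result is again acylindrically hyperbolic, and it contains a hyperbolically embedded $F_2$ \cite[Theorem 2.24]{DGO}. A basis of this $F_2$ is a marking, by \cite[Proposition 4.35]{DGO}.
\end{proof}

For the rest of this section, fix a marking $(a,b)$ of a group $M$ and an element $t\in M\smallsetminus\gen{a,b}$. Choose $X\ni t$ with $\{\gen a,\gen b\}\h(M,X)$ \cite[Corollary 4.27]{DGO}. We work in the Cayley graph of $M$ for the alphabet $X\sqcup\gen a\sqcup\gen b$, which is hyperbolic. Consider words
\begin{equation}\label{eq:word}
W=t\,a^{i_1}b^{j_1}\cdots a^{i_l}b^{j_l},
\end{equation}
where the $\abs{i_s}$ are pairwise distinct, the $\abs{j_s}$ are pairwise distinct, and all of them are at least $m$. Let $r\in M$ be the element represented by $W$, let $L=2l+1$ be the length of $W$, and let $\gamma$ be the bi-infinite path through $1$ labelled by the powers of $W$.

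\begin{lemma}\label{lem:words}
There are constants $m,l_0,\theta_0$ such that the following hold for every word \eqref{eq:word} with $l\ge l_0$.
\begin{itemize}
\item[(i)] The image of $(a,b)$ is a marking of $M/\ncl r$.
\item[(ii)] The path $\gamma$ is a $(4,1)$-quasi-geodesic. For $g\notin\gen r$, the nearest point projection of $g\gamma$ to $\gamma$ has diameter at most $\theta_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is due to Hull: for large $m$ and $l$, the cyclic shifts of $W^{\pm1}$ satisfy the small cancellation hypothesis of \cite[Lemma 4.4]{Hu}, by \cite[Proposition 5.3]{Hu}.

For large $m$, subwords of powers of $W^{\pm1}$ satisfy the hypotheses of \cite[Lemma 4.21]{DGO}. Part (a) of that lemma says that $\gamma$ is a $(4,1)$-quasi-geodesic. Suppose that the projection of $g\gamma$ to $\gamma$ is large. By hyperbolicity, $\gamma$ and $g\gamma$ then have long subpaths with uniformly close endpoints. Part (b) of the same lemma gives seven consecutive syllables of $\gamma$ lying in the same cosets of $\gen a$ and $\gen b$ as seven consecutive syllables of $g\gamma$ or of its reverse. Among the six junctions of these syllables, at most two carry the letter $t$ on one of the paths. At any other junction the two paths share a vertex, because $\gen a\cap\gen b=\{1\}$. Two such junctions are adjacent, so the paths share a syllable. The absolute value of its exponent determines its position in $W$, and the sign determines its direction. Hence $g\in\gen r$.
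\end{proof}

\subsection{Projections}
Put $\cA=M/\gen r$ and $\cY=\cA\sqcup M$. We call $A=g\gen r\in\cA$ an \emph{axis}, and attach to it the oriented line that parametrizes $g\gamma$ by arc length. Its stabilizer $R_A=g\gen rg^{-1}$ acts on this line by translations through the multiples of $L$.

\begin{lemma}\label{lem:proj}
There is a constant $\theta>0$, independent of $W$, and there is an $M$-equivariant choice of points $\pi_A(Y)$ on the line of $A$, for $A\in\cA$ and $Y\in\cY\smallsetminus\{A\}$, with the following properties. Write $\alpha_A(Y,Z)=\pi_A(Z)-\pi_A(Y)\in\R$ and $d_A=\abs{\alpha_A}$.
\begin{enumerate}[\upshape(P1)]
\item If $A'$ is an axis and $d_A(A',Z)>\theta$, then $\pi_{A'}(A)=\pi_{A'}(Z)$.
\item For given $Y,Z$, only finitely many $A$ satisfy $d_A(Y,Z)>\theta$.
\item For given $g\in M$, the numbers $d_A(1,g)$ are bounded independently of $A$ and $W$.
\item If $L$ is large enough, then there is a function from $\ncl r$ to a well-ordered set, called complexity, such that for each $k\in\ncl r\smallsetminus\{1\}$ there are $A\in\cA$ and $\rho\in R_A$ for which $d_A(1,k)>L/10$ and $\rho k$ has smaller complexity than $k$.
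\end{enumerate}
\end{lemma}

\begin{proof}
Regard the elements of $M$ as one-point spaces. By Lemma~\ref{lem:words}(ii), $\cY$ is a family of points and uniform quasi-geodesics in a fixed hyperbolic space, with uniformly bounded mutual projections. As usual, nearest point projections then satisfy the projection axioms of \cite{BBF} with a uniform constant (see also \cite[Section 4.5]{DGO}). They satisfy (P3) because they are coarsely Lipschitz. By \cite[Theorem 4.1 and its proof]{BBFS}, they can be perturbed equivariantly, by a uniformly bounded amount, so that (P1) holds as an equality of sets. Let $\pi_A(Y)$ be the midpoint of the convex hull of the perturbed projection. This gives (P1)--(P3).

The groups $R_A$, together with trivial groups at the points of $M$, form an equivariant $L$-spinning family in the sense of Clay and Mangahas. Property (P4) is \cite[Proposition 3.2]{CM}, applied to the vertex $1\in\cY$. That proposition also allows the shortening to occur at the vertex $1$ or $k$, but this cannot happen here because the groups at these vertices are trivial. The lower bound that it requires on $L$ is given explicitly in terms of the constants of the projection complex, and these depend only on $\theta$.
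\end{proof}

We call $\alpha_A(Y,Z)$ the \emph{angle} of the pair $(Y,Z)$ at $A$, and we set
\[
S(Y,Z)\coloneqq\{A\in\cA\smallsetminus\{Y,Z\}\mid d_A(Y,Z)>2\theta\}.
\]
The next lemma is essentially contained in \cite[Sections 2 and 3]{BBFS}.

\begin{lemma}\label{lem:order}
The sets $S(Y,Z)$ carry natural total orders, reversed on exchanging $Y$ and $Z$, with the following properties.
\begin{itemize}
\item[(i)] If $A\in S(Y,Z)$, then $S(Y,Z)$ is the concatenation of $S(Y,A)$, $\{A\}$ and $S(A,Z)$. At an axis in $S(Y,A)$, respectively $S(A,Z)$, the angle of $(Y,Z)$ equals that of $(Y,A)$, respectively $(A,Z)$.
\item[(ii)] For any $Y'\in\cY$, all but at most two axes $A\in S(Y,Z)\smallsetminus\{Y'\}$ satisfy $\pi_A(Y')\in\{\pi_A(Y),\pi_A(Z)\}$.
\end{itemize}
\end{lemma}

\begin{proof}
For distinct $A,A'\in S(Y,Z)$, either $d_A(Y,A')>\theta$ or $d_A(A',Z)>\theta$. In the first case, two applications of (P1) give
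\[
\pi_{A'}(A)=\pi_{A'}(Y)\quad\text{and}\quad\pi_A(A')=\pi_A(Z),
\]
and we write $A<A'$. Then $A'\in S(A,Z)$, with the same angle. The second case is symmetric and gives $A'<A$. Conversely, let $A\in S(Y,Z)$ and $A'\in S(A,Z)$. By (P1), $A'\ne Y$ and $\pi_A(A')=\pi_A(Z)$. So $d_A(Y,A')>\theta$, and hence $\pi_{A'}(A)=\pi_{A'}(Y)$. Thus $S(A,Z)=\{A'\in S(Y,Z)\mid A<A'\}$, and symmetrically for $S(Y,A)$. In particular $A<A'$ implies $S(A',Z)\subseteq S(A,Z)$, so the relation is transitive. This proves (i).

For (ii), take $A_1<A_2<A_3$ in $S(Y,Z)\smallsetminus\{Y'\}$. If $d_{A_2}(Y,Y')>\theta$, then $d_{A_2}(A_1,Y')>\theta$, so $\pi_{A_1}(Y')=\pi_{A_1}(A_2)=\pi_{A_1}(Z)$. Otherwise $d_{A_2}(Y',Z)>\theta$, and likewise $\pi_{A_3}(Y')=\pi_{A_3}(Y)$. So there cannot be three exceptions.
\end{proof}

\section{Proof of Theorem \ref{thm:split}}\label{sec:split}

A \emph{$G$-boundary} is a minimal, strongly proximal compact Hausdorff $G$-space. In such a space, the orbit of any finite tuple meets every neighbourhood of the diagonal. The \emph{Furstenberg boundary} $\bd G$ is the $G$-boundary that maps equivariantly onto all the others. We need two facts about it. First, the inclusion $C(\bd G)\subseteq\ell^\infty(G)$ given by an orbit admits a positive unital equivariant retraction \cite[Theorem 3.11]{KK}. Second, if $N\lhd G$ then the action of $N$ on $\bd N$ extends to $G$ \cite[Lemma 5.2]{BKKO}.

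For a compact Hausdorff $G$-space $Z$, equip $C(Z)/\R$ with the norm $\osc f=\max f-\min f$, and write $f(x,y)=f(x)-f(y)$. By a \emph{cocycle on $Z$} we mean a bounded map $\beta\colon G\to C(Z)/\R$ such that
\begin{equation}\label{eq:cocycle}
\beta(gh)(x,y)=\beta(g)(x,y)+\beta(h)(g^{-1}x,g^{-1}y).
\end{equation}
If $b\colon G\to C(Z)$ is a bounded lift of $\beta$, then $b(g)+gb(h)-b(gh)$ is a constant function for all $g,h$. These constants define a class $[\beta]\in\Hb(G)$.

A net $(g_i)$ \emph{contracts} a tuple of points if the images of the tuple under $g_i^{-1}$ eventually lie in any given neighbourhood of the diagonal. Define the compact set
\[
I_\beta(x,y)\coloneqq\{\lim\beta(g_i)(x,y)\mid(g_i)\text{ contracts }(x,y)\text{ and the limit exists}\}\subseteq\R.
\]
By \eqref{eq:cocycle}, replacing $(g_i)$ by $(g_ih)$, for a fixed $h$, gives another contracting net with the same limit.

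\begin{lemma}\label{lem:upper}
Every $\omega\in\Hb(G)$ equals $[\beta]$ for a cocycle $\beta$ on $\bd G$, which is unique up to adding a coboundary $g\mapsto gf-f$. Moreover, $\diam I_\beta(x,y)\le2\norm\omega$ for all $x,y\in\bd G$.
\end{lemma}

\begin{proof}
As an equivariant retract of $\ell^\infty(G)$, the module $C(\bd G)$ has no bounded cohomology in positive degrees. So the connecting map $H^1_b(G;C(\bd G)/\R)\to\Hb(G)$ is bijective, which is the first claim.

Let $c$ be a bounded $2$-cocycle representing $\omega$. The functions $b(g)\colon x\mapsto c(x^{-1},g)$ on $G$ satisfy $b(g)+gb(h)-b(gh)=c(g,h)$. Applying the retraction, we obtain a cocycle $\beta$ representing $\omega$ with $\osc\beta(g)\le2\norm c_\infty$ for all $g$. Since $\beta(g)-\beta(h)=h\beta(h^{-1}g)$, we get $\diam I_\beta(x,y)\le2\norm c_\infty$. Adding the coboundary of $f$ to $\beta$ only translates $I_\beta(x,y)$ by $-f(x,y)$. So the diameter does not depend on the choice of $\beta$, and we may take the infimum over $c$.
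\end{proof}

\begin{lemma}\label{lem:contract}
Let $\beta$ be a cocycle on $Z$, let $s\in I_\beta(x,y)$, and let $\mathbf z$ be a finite tuple in some $G$-boundary. Then $s$ is the limit of $\beta(g_i)(x,y)$ along a net that contracts both $(x,y)$ and $\mathbf z$.
\end{lemma}

\begin{proof}
Take a net $(g_i)$ realizing $s$, and pass to a subnet so that $g_i^{-1}\mathbf z\to\mathbf z'$. Given an open neighbourhood $U$ of the diagonal, choose $h$ with $h^{-1}\mathbf z'\in U$. The net $(g_ih)$ still realizes $s$, and eventually $(g_ih)^{-1}\mathbf z\in U$. As $U$ is arbitrary, the lemma follows.
\end{proof}

The next proposition is the heart of the proof.

\begin{proposition}\label{prop:extend}
Let $N\lhd G$, and let $\omega=[\beta]\in\Hb(N)^G$, where $\beta$ is a cocycle of $N$ on $\bd N$. Then $\beta$ extends to a cocycle $\hat\beta$ of $G$ on $\bd N$. The class $\hat\omega\coloneqq[\hat\beta]$ depends only on $\omega$, it depends linearly on it, and
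\begin{equation}\label{eq:norm}
\norm{\hat\omega}=\norm\omega=\tfrac12\sup_{x,y\in\bd N}\diam I_\beta(x,y).
\end{equation}
\end{proposition}

\begin{proof}
The module $C(\bd N)/\R$ has no non-zero $N$-invariant vector. Indeed, if $nf-f$ is constant for all $n\in N$, then these constants form a bounded homomorphism and so vanish, and $f$ is constant by minimality.

For $g\in G$, the cocycle $n\mapsto g\beta(g^{-1}ng)$ also represents $\omega$. So there is a unique $\hat\beta(g)\in C(\bd N)/\R$ with
\begin{equation}\label{eq:hat}
g\beta(g^{-1}ng)-\beta(n)=n\hat\beta(g)-\hat\beta(g)\quad\text{for all }n\in N.
\end{equation}
Uniqueness implies that $\hat\beta$ extends $\beta$, satisfies \eqref{eq:cocycle}, depends linearly on $\beta$, and is a coboundary if $\beta$ is one.

Let $\mu(x,y)$ be the midpoint of the convex hull of $I_\beta(x,y)$, a set which is non-empty by proximality. The function $\mu$ is bounded and antisymmetric. If a net $(n_i)$ in $N$ contracts $(x,y)$, then $(gn_ig^{-1})$ contracts $(gx,gy)$. Evaluating \eqref{eq:hat} for $n=gn_ig^{-1}$ at $(gx,gy)$, we find that $I_\beta(gx,gy)=I_\beta(x,y)+\hat\beta(g)(gx,gy)$. Hence
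\begin{equation}\label{eq:mu}
\mu(gx,gy)-\mu(x,y)=\hat\beta(g)(gx,gy).
\end{equation}
This shows that $\hat\beta$ is bounded, and that
\[
\kappa(x,y,z)\coloneqq\mu(x,y)+\mu(y,z)+\mu(z,x)
\]
is a $G$-invariant homogeneous $2$-cocycle.

Fix $o\in\bd N$, and lift $\hat\beta(g)$ to the function that vanishes at $go$. Evaluating at $gho$, we see that $\hat\omega$ is represented by $(g,h)\mapsto\hat\beta(g)(gho,go)$. With $u(g)=\mu(o,go)$, equation \eqref{eq:mu} gives
\[
\kappa(o,go,gho)=\delta u(g,h)-\hat\beta(g)(gho,go).
\]
Therefore $\norm{\hat\omega}\le\norm\kappa_\infty$.

Let $\Delta=\sup\diam I_\beta(x,y)$. We claim that $\norm\kappa_\infty\le\Delta/2$. Given $x,y,z$, let $J\subseteq\R^3$ be the set of limits of
\[
\bigl(\beta(n_i)(x,y),\ \beta(n_i)(y,z),\ \beta(n_i)(z,x)\bigr)
\]
along nets in $N$ that contract $(x,y,z)$. The coordinates of each point of $J$ sum to zero. By Lemma~\ref{lem:contract}, the three coordinate projections of $J$ are exactly $I_\beta(x,y)$, $I_\beta(y,z)$ and $I_\beta(z,x)$. Write their convex hulls as $[\mu_j-r_j,\mu_j+r_j]$, numbered so that $r_1$ is the largest radius. At a point of $J$ where the corresponding coordinate equals $\mu_1+r_1$, we get
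\[
0\ge(\mu_1+r_1)+(\mu_2-r_2)+(\mu_3-r_3).
\]
So $\kappa(x,y,z)=\mu_1+\mu_2+\mu_3\le r_3\le\Delta/2$. Since $\kappa$ is alternating, the claim follows.

Finally, $\hat\omega$ restricts to $\omega$. Using Lemma~\ref{lem:upper} for $N$, we obtain $\norm\omega\le\norm{\hat\omega}\le\Delta/2\le\norm\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The kernel of the restriction $\Hb(G)\to\Hb(N)^G$ is the image of $p^*$ \cite[Theorem 12.4.2]{Mo}. So, by Proposition~\ref{prop:extend}, the map in the statement is linear, surjective and of norm at most one. It remains to prove that
\begin{equation}\label{eq:add}
\norm{p^*\xi+\hat\omega}\ge\norm\xi+\norm\omega,
\end{equation}
which also gives the uniqueness of the norm-preserving extension.

Let $\overline G=G/N$. Represent $\omega$ by $\beta$ on $\bd N$, and $\xi$ by $\beta'$ on $\bd\overline G$. Both spaces are $G$-boundaries, so $\bd G$ maps equivariantly to $Z\coloneqq\bd N\times\bd\overline G$. This map is onto, because $N$ acts minimally on the first factor and trivially on the second. The cocycle $\sigma(g)=\hat\beta(g)+\beta'(p(g))$ on $Z$ represents $p^*\xi+\hat\omega$. Pulling it back to $\bd G$ and using Lemmas~\ref{lem:contract} and~\ref{lem:upper}, we see that every set $I_\sigma$ has diameter at most $2\norm{p^*\xi+\hat\omega}$.

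Let $s\in I_\beta(x,y)$ be realized by a net $(n_i)$ in $N$, and let $s'\in I_{\beta'}(x',y')$ be realized by a net $(p(g_j))$. For fixed $j$, the net $(n_ig_j)_i$ contracts $(x,y)$ and satisfies $\hat\beta(n_ig_j)(x,y)\to s$, while $p(n_ig_j)=p(g_j)$. Taking $j$ large and then $i$ large, we obtain
\[
I_\beta(x,y)+I_{\beta'}(x',y')\subseteq I_\sigma\bigl((x,x'),(y,y')\bigr).
\]
Diameters of subsets of $\R$ add under sums. So \eqref{eq:add} follows from \eqref{eq:norm}, applied to $N\lhd G$ and to $\overline G\lhd\overline G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scl}]
Since $H^2(G)=0$, the norm-preserving extension of $[\delta q]$ equals $[\delta\hat q]$ for some $\hat q\in Q_h(G)$. Then $\hat q|_N-q$ is a $G$-invariant homomorphism, and $D(\hat q)=D(q)$ by Lemma~\ref{lem:defect}. For $x\in[G,N]$ it follows that $\abs{q(x)}=\abs{\hat q(x)}\le2D(q)\scl_G(x)$. By \cite{KKMM}, $\scl_{G,N}(x)$ is the supremum of $\abs{q(x)}/2D(q)$ over the $G$-invariant $q\in Q_h(N)$ of non-zero defect. So $\scl_{G,N}(x)\le\scl_G(x)$. The opposite inequality is clear.
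\end{proof}

\section{Quasimorphisms on small cancellation quotients}\label{sec:sc}

In this section and the next, $V$ is a finite-dimensional normed space.

\begin{proposition}\label{prop:fill}
Let $(a,b)$ be a marking of $M$, and let $\psi\colon M\to V$ be an odd quasimorphism. Given $t\in M$, a finite set $F\subseteq M$ and $\varepsilon>0$, there are an epimorphism $M\to\overline M$, $g\mapsto\bar g$, and an odd quasimorphism $\bar\psi\colon\overline M\to V$ such that
\begin{enumerate}[\upshape(a)]
\item $(\bar a,\bar b)$ is a marking of $\overline M$, and $\bar t\in\gen{\bar a,\bar b}$,
\item $\bar\psi(\bar g)=\psi(g)$ for all $g\in F$,
\item $D(\bar\psi)\le D(\psi)+\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $t\notin\gen{a,b}$. Let $m$ and $\theta$ be given by Lemmas~\ref{lem:words} and~\ref{lem:proj}. By (P3), there is a constant $K\ge2\theta$, independent of the word $W$, with $d_A(1,g)\le K$ for all $g\in F$ and all axes $A$.

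\smallskip\noindent\emph{Step 1: the relator.}
For $s\ge1$ and $n=4^sm$, put $w_s=a^nb^na^{2n}b^{2n}a^{-3n}b^{-3n}$. The exponent sums of $w_s$ vanish, so $\psi(w_s)$ is bounded independently of $s$. Hence, for fixed $k$, the values of $\psi$ on the products $w_{ik+1}\cdots w_{ik+k}$, $i\ge0$, form a bounded sequence in $V$. Choose two of these products $u,u'$, with different indices $i$, such that $\norm{\psi(u)-\psi(u')}\le1$. The word
\[
W=t\,u\,a^m\,(u')^{-1}\,b^m
\]
has the form \eqref{eq:word}, with $L=12k+3$. The vector $v\coloneqq\psi^h(r)$ is bounded independently of $k$. From now on $k$ is large, so that $L$ is large compared with $K$ and $\norm v$. By Lemma~\ref{lem:words}(i), $\overline M\coloneqq M/\ncl r$ satisfies (a).

\smallskip\noindent\emph{Step 2: making $\psi$ bounded on $\gen r$.}
Call an axis $A$ \emph{exceptional} for a triple of points of $M$ if their projections to $A$ are pairwise distinct and two of them are more than $K$ apart. By Lemma~\ref{lem:order}(ii), a triple has at most six exceptional axes.

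For $x,y\in M$, let $\varphi(x,y)$ be the sum of the angles $\alpha_A(x,y)$ of absolute value greater than $K$. At each axis, the three angles of a triangle sum to zero. So only exceptional axes contribute to the sum of $\varphi$ around the triangle, and each contributes at most $2K$ in absolute value. Thus $\varphi$ is an odd quasimorphism with $D(\varphi)\le12K$, and it vanishes on $F$.

Let $A_0=\gen r\in\cA$ and $n\ne0$. The angle of $(1,r^n)$ at $A_0$ is $nL$. Its other large angles cancel in pairs, by Lemma~\ref{lem:order}(i), because $(A_0,r^n)$ is a translate of $(A_0,1)$. Hence $\varphi(r^n)=nL$, and
\[
\psi'\coloneqq\psi-\varphi\,v/L
\]
is bounded on $\gen r$. It agrees with $\psi$ on $F$, and its defect $D'$ is at most $D(\psi)+12K\norm v/L$.

We extend $\psi'$ to $\cY\times\cY$ by $\psi'(Y,Z)=\Av\psi'(p_Y,p_Z)$. Here $p_A$ ranges over the coset $A$, and $p_x=x$ for $x\in M$. The extension is invariant and antisymmetric, and its sum around any triangle in $\cY$ has norm at most $D'$.

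\smallskip\noindent\emph{Step 3: cutting at large angles.}
Given thresholds $T=(T_A)_{A\in\cA}$ with $T_A\ge K$, and $x,y\in M$, let $A_1<\dots<A_n$ be the axes with $d_A(x,y)>T_A$. We say that these axes \emph{lie on} the pair $(x,y)$, and we set
\[
\psi_T(x,y)=\psi'(x,A_1)+\psi'(A_1,A_2)+\dots+\psi'(A_n,y).
\]
For $n=0$ this means $\psi'(x,y)$.

Consider a triangle in $M$. By Lemma~\ref{lem:order}(i), if an axis lies on two sides, then the same axes lie on both sides between their common vertex and that axis, in the same order. So if some axis lies on all three sides, the sum of $\psi_T$ around the triangle is zero. Otherwise, cancel the common initial segments at the three vertices. What remains is the sum of $\psi'$ around a polygon with $3+n_T$ vertices, where $n_T$ is the number of axes that lie on exactly one side. In both cases the sum has norm at most $(1+n_T)D'$.

Now choose the $T_A$ independently at random, with $\log T_A$ uniform in the interval $[\log K,\log(L/100)]$. Define $\chi(x,y)$ to be the expectation of $\psi_T(x,y)$. The function $\chi$ is invariant and antisymmetric, and it agrees with $\psi$ on $F$.

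Only an exceptional axis $A$ can lie on exactly one side of a triangle. If $d\ge d'$ are the two largest of its three distances $d_A$, this happens precisely when $T_A\in[d',d)$. Since $d\le2d'$, the probability of this event is at most $\eta\coloneqq\log2/\log(L/100K)$. Therefore, for large $k$,
\begin{equation}\label{eq:chi}
D(\chi)\le(1+6\eta)D'\le D(\psi)+\varepsilon.
\end{equation}

\smallskip\noindent\emph{Step 4: reduced pairs.}
Call a pair $(x,y)\in M^2$ \emph{reduced} if each of its angles is at distance more than $L/100$ from all non-zero multiples of $L$. Call $g$ reduced if $(1,g)$ is reduced. The elements of $F$ are reduced. We claim the following.
\begin{itemize}
\item[($*$)] If $(x,y)$ is reduced, $d_A(x,y)>L/100$ and $\rho\in R_A$, then $(x,\rho y)$ is reduced and $\chi(x,\rho y)=\chi(x,y)$.
\end{itemize}
Indeed, $\alpha_A(x,y)$ is more than $L/100$ away from \emph{all} multiples of $L$, so the same is true of $\alpha_A(x,\rho y)$. Hence $A$ lies on both pairs for every value of the random thresholds. Split both pairs at $A$ using Lemma~\ref{lem:order}(i). Since $(A,\rho y)$ is a translate of $(A,y)$, both assertions follow.

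Next we show that every element of $\overline M$ has a reduced preimage. Put
\[
\lambda(Y,Z)=\sum_{A\in S(Y,Z)}\bigl(d_A(Y,Z)-2\theta\bigr).
\]
If $g$ is not reduced, then there are $A$ and $\rho\in R_A$ with $d_A(1,g)\ge99L/100$ and $d_A(1,\rho g)\le L/100$. Parts (i) and (ii) of Lemma~\ref{lem:order} give, respectively,
\begin{align*}
\lambda(1,g)&\ge\lambda(1,A)+\lambda(A,g)+99L/100-2\theta,\\
\lambda(1,\rho g)&\le\lambda(1,A)+\lambda(A,\rho g)+L/100+4\theta.
\end{align*}
In the second line, each of the two possible exceptions in (ii) costs at most $2\theta$. As $\lambda(A,\rho g)=\lambda(A,g)$, replacing $g$ by $\rho g$ lowers $\lambda(1,g)$ by at least $L/2$. After finitely many replacements we reach a reduced element with the same image as $g$.

\smallskip\noindent\emph{Step 5: descending to $\overline M$.}
We bend paths, as in \cite{DHS,CM}. Let $n\in\{2,3\}$, and let $g_1,\dots,g_n$ be reduced elements whose product lies in $\ncl r$. Put $x_0=1$ and $x_i=g_1\cdots g_i$. If $x_n\ne1$, then (P4) provides $A$ and $\rho\in R_A$ such that $d_A(x_0,x_n)>L/10$ and $\rho x_n$ has smaller complexity than $x_n$. For some $i$ we have $d_A(x_{i-1},x_i)>L/30$. Replace $x_j$ by $\rho x_j$ for all $j\ge i$. By ($*$) and invariance, the consecutive pairs remain reduced and keep their values of $\chi$. After finitely many such moves we have $x_n=1$.

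For $n=2$ this shows that $\bar\psi(\bar g)\coloneqq\chi(g)$, for $g$ reduced, is well defined and odd. For $n=3$ it shows that $D(\bar\psi)\le D(\chi)$. So (b) holds, and (c) follows from \eqref{eq:chi}.
\end{proof}

\section{Enlargements}\label{sec:enlarge}

Throughout this section, $\Gamma$ is a finitely generated perfect group and $\psi\colon\Gamma\to V$ is an odd quasimorphism with $D(\psi)\le1$.

\begin{definition}
An \emph{enlargement} of $(\Gamma,\psi)$ is a finitely generated group $M\geqslant\Gamma$ that is hyperbolic relative to $\Gamma$, together with an odd extension of $\psi$ to $M$ of defect at most $1$.
\end{definition}

Our first enlargement lowers commutator length. The gluing over an amenable subgroup follows the idea of \cite{BBFIPP}.

\begin{lemma}\label{lem:cl}
If $g\in\Gamma$ has infinite order, then there is an enlargement in which $g$ is a product of $k$ commutators, where $4k\le\norm{\psi(g)}+7$.
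\end{lemma}

\begin{proof}
Let $v=\psi^h(g)$, and let $k\ge1$ be minimal with $4k-2\ge\norm v$. Then $4k\le\norm v+6\le\norm{\psi(g)}+7$. Let $P$ be the free group on $x_1,y_1,\dots,x_k,y_k$, and let $w=\prod_i[x_i,y_i]$. Since $\scl_P(w)=k-\frac12$, Bavard duality gives $q\in Q_h(P)$ with $D(q)=2$ and $q(w)=4k-2$ (see \cite{Ca}). Apply Lemma~\ref{lem:defect} to $q$ and multiply by $v/(4k-2)$. This gives an odd map $\psi_P\colon P\to V$ with $D(\psi_P)\le1$ and $\psi_P^h(w)=v$.

The group $P$ is hyperbolic relative to $\gen w$, so $M\coloneqq\Gamma*_{g=w}P$ is hyperbolic relative to $\Gamma$ by (R2). The edges of its Bass--Serre tree are the left cosets of $\gen g$. For $x,y\in M$, let $e_1,\dots,e_n$ be the edges of the geodesic from $x\Gamma$ to $y\Gamma$, and put
\[
\psi_M(x,y)=\Av\bigl(\psi(x,p_{e_1})+\psi_P(p_{e_1},p_{e_2})+\psi(p_{e_2},p_{e_3})+\dots+\psi(p_{e_n},y)\bigr).
\]
The expression in brackets is a bounded function of the points $p_{e_i}\in e_i$, because $\psi^h(g)=\psi_P^h(w)$. So $\psi_M$ is a well-defined odd extension of $\psi$. Three points of $M$ determine a tripod in the tree. For any choice of the points $p_e$, the terms along its legs cancel, leaving the sum of $\psi$ or $\psi_P$ around one triangle in the central coset. Hence $D(\psi_M)\le1$.
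\end{proof}

Killing homology takes more work. We start with a relative hyperbolization lemma. Its use of surgery on a null-homotopic knot is borrowed from Boileau and Wang \cite{BW}.

\begin{lemma}\label{lem:hyperbolize}
Let $f\colon\Gamma\to\Lambda$ be a homomorphism, and let $z\in H_2(\Gamma;\Q)$ satisfy $f_*z=0$. Then $f$ extends to a finitely generated group $M\geqslant\Gamma$, hyperbolic relative to $\Gamma$, such that $z$ vanishes in $H_2(M;\Q)$.
\end{lemma}

\begin{proof}
Replace $z$ by a positive multiple. We may then assume that it is represented by a closed connected oriented surface $\Sigma$ of genus at least two, with a homomorphism $j\colon H\coloneqq\pi_1\Sigma\to\Gamma$. We may also assume that $f\circ j$ extends to $\pi_1Y$ for a compact connected oriented $3$-manifold $Y$ with boundary $\Sigma$.

By Myers' theorem \cite[Theorem 1.1]{My} and Thurston's hyperbolization theorem, $Y$ contains a null-homotopic knot whose complement is hyperbolic with totally geodesic boundary. A sufficiently long surgery on this knot gives a compact hyperbolic manifold $Y'$ with totally geodesic boundary $\Sigma$. The peripheral torus of the knot has trivial image in $\pi_1Y$, so $f\circ j$ extends to a homomorphism $f'\colon P\coloneqq\pi_1Y'\to\Lambda$. The group $P$ is hyperbolic and residually finite. Its subgroup $H$ is quasiconvex and malnormal, so $P$ is hyperbolic relative to $H$.

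Take $\mathcal F$ from (R3), and a finite index subgroup $P_0\lhd P$ disjoint from $\mathcal F$. Put $H_0=H\cap P_0$ and $N=H_0\cap\ker j$. Then $\overline P=P/\ncl N$ is hyperbolic relative to $H/N$, the map $f'$ factors through $\overline P$, and $j$ embeds $C\coloneqq H_0/N$ in $\Gamma$. Let $g_1,\dots,g_d$ represent the cosets of $P_0H$ in $P$. The image $\overline P_0$ of $P_0$ has finite index in $\overline P$, so it is hyperbolic relative to the subgroups $g_iCg_i^{-1}$. By (R2), applied $d$ times,
\[
M\coloneqq\gen[\big]{\Gamma*\overline P_0,\ s_1,\dots,s_d\ \big|\ s_ij(c)s_i^{-1}=g_icg_i^{-1}\text{ for }c\in C,\ 1\le i\le d}
\]
is hyperbolic relative to $\Gamma$. We extend $f$ to $M$ by using $f'$ on $\overline P_0$ and sending $s_i$ to $f'(g_i)$.

The cover of $Y'$ corresponding to $P_0$ has $d$ boundary components, whose fundamental classes sum to zero in $H_2(P_0;\Q)$. Conjugations act trivially on the homology of $M$, so each of these classes maps to $[H:H_0]\,z$ in $H_2(M;\Q)$. Hence $z$ vanishes there.
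\end{proof}

We also need to glue over a non-amenable subgroup. This is possible when the quasimorphisms are nearly additive along it.

\begin{lemma}\label{lem:amalgam}
Let $\Lambda=P*_CM$, where $C$ is almost malnormal in $M$. Let $\psi_P\colon P\to V$ and $\psi_M\colon M\to V$ be odd maps that agree on $C$. Suppose that $D(\psi_P)\le1$, that $D(\psi_M)\le\frac17$, and that
\begin{equation}\label{eq:small}
\norm{\psi_P(g)+\psi_P(c)-\psi_P(gc)}\le\tfrac17\quad\text{for all }g\in P,\ c\in C.
\end{equation}
Then $\psi_P$ has an odd extension to $\Lambda$ of defect at most $1$.
\end{lemma}

\begin{proof}
In the Bass--Serre tree, an ordered pair $(e,e')$ of distinct edges at a vertex of type $M$ has finite stabilizer. So we can choose, equivariantly, a finitely supported probability measure $p(e,e')$ on the coset $e$. We treat these measures as points, extending the two-variable functions $\psi_P$ and $\psi_M$ bilinearly. If the geodesic from $xP$ to $yP$ has edges $e_1,e_1',\dots,e_n,e_n'$, put $p_i=p(e_i,e_i')$, $p_i'=p(e_i',e_i)$, and
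\[
\psi_\Lambda(x,y)=\psi_P(x,p_1)+\psi_M(p_1,p_1')+\psi_P(p_1',p_2)+\dots+\psi_P(p_n',y).
\]
This is an odd extension of $\psi_P$.

Consider the sum of $\psi_\Lambda$ around a triangle, and the corresponding tripod. If its centre has type $P$, everything cancels except the sum of $\psi_P$ around one triangle. Suppose that the centre has type $M$, and denote the three edges of the tripod at the centre by $e_1,e_2,e_3$. Write $p_{i,j}=p(e_i,e_j)$, with indices modulo $3$. After cancellation there remains
\[
\sum_{i=1}^3\bigl(\psi_P(p_{i,i-1},x_i)+\psi_P(x_i,p_{i,i+1})+\psi_M(p_{i,i+1},p_{i+1,i})\bigr),
\]
where $x_i$ is supported in the coset of $P$ containing $e_i$. By \eqref{eq:small}, the sum of the first two terms is within $\frac17$ of $\psi_P(p_{i,i-1},p_{i,i+1})=\psi_M(p_{i,i-1},p_{i,i+1})$. After these three replacements we have the sum of $\psi_M$ around a hexagon. So the total has norm at most $\frac37+\frac47=1$.
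\end{proof}

\begin{proposition}\label{prop:kill}
For every $z\in H_2(\Gamma;\Q)$ there is an enlargement $M$ of $(\Gamma,\psi)$ such that $z$ vanishes in $H_2(M;\Q)$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:hyperbolize}, with $\Lambda$ trivial, gives a group $M_1$, hyperbolic relative to $\Gamma$, in which $z$ vanishes. By (R1), $\psi$ has an odd extension $\psi_1$ to $M_1$ of finite, but possibly large, defect. We dilute this defect in a wreath product.

Choose an integer $n\ge7\max\{1,D(\psi_1)\}$. On $P=\Gamma^n\rtimes\Z/n\Z$, where the cyclic group permutes the factors, define
\[
\psi_P\bigl((g_1,\dots,g_n)\tau\bigr)=\frac1n\sum_{i=1}^n\psi(g_i).
\]
This map is odd and has defect at most $1$. Let $C\cong\Gamma$ be the first factor of $\Gamma^n$. Multiplying by an element of $C$ changes only one coordinate, so \eqref{eq:small} holds. Moreover, $\psi_P$ agrees with $\psi_1/n$ on $C$. By Lemma~\ref{lem:amalgam}, $\psi_P$ extends to an odd map $\psi_\Lambda$ of defect at most $1$ on $\Lambda\coloneqq P*_CM_1$.

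Let $f\colon\Gamma\to\Gamma^n\leqslant\Lambda$ be the diagonal embedding, so that $\psi_\Lambda\circ f=\psi$. Since $\Gamma$ is perfect, the K\"unneth formula shows that $f_*z$ is the sum of the copies of $z$ in the $n$ factors. These copies are conjugate in $P$, and the first one vanishes in $M_1$. Hence $f_*z=0$. Now apply Lemma~\ref{lem:hyperbolize} to $f$, and pull $\psi_\Lambda$ back to the resulting group $M$.
\end{proof}

\section{Proofs of Theorems \ref{thm:quotient} and \ref{thm:main}}\label{sec:proof}

We first isolate the properties that we will arrange in the limit.

\begin{lemma}\label{lem:criterion}
Let $\Gamma$ be a perfect group, $B$ a Banach space, and $\psi\colon\Gamma\to B$ an odd map with $D(\psi)\le1$. Suppose that
\begin{itemize}
\item[(i)] every vector of $B$ lies within distance $2$ of a point of $\psi(\Gamma)$,
\item[(ii)] $4\scl(g)\le\norm{\psi(g)}+8$ for all $g\in\Gamma$,
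\item[(iii)] $H_2(\Gamma;\Q)=0$.
\end{itemize}
Then $f\mapsto[\delta(f\circ\psi)]$ is an isometric isomorphism $B^*\to\Hb(\Gamma)$.
\end{lemma}

\begin{proof}
The map has norm at most $1$. If $f$ is in its kernel, then $f\circ\psi$ is bounded, because $\Gamma$ is perfect. Then $f=0$ by (i). So it suffices to show that each class $\omega$ has a preimage of norm at most $\norm\omega$.

By (iii), $\omega=[\delta q]$ for some $q\in Q_h(\Gamma)$. Bavard's inequality, Lemma~\ref{lem:defect} and (ii) give
\begin{equation}\label{eq:dominate}
\abs{q(g)}\le2D(q)\scl(g)\le\norm\omega\bigl(\norm{\psi(g)}+8\bigr).
\end{equation}
For each $v\in B$ choose $g_v\in\Gamma$ with $\norm{\psi(g_v)-v}\le2$. The values of $\psi$ on the elements $g_{v+w}^{-1}g_vg_w$ are uniformly bounded. By \eqref{eq:dominate}, $v\mapsto q(g_v)$ is therefore a quasimorphism on the abelian group $B$. Its homogenization $f$ is additive, and $\abs{f(v)}\le\norm\omega\norm v$ by \eqref{eq:dominate}. So $f\in B^*$ and $\norm f\le\norm\omega$. Finally, $\psi$ is bounded on the elements $g^{-1}g_{\psi(g)}$, so $q-f\circ\psi$ is bounded.
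\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
We construct epimorphisms $G\to\Gamma_0\to\Gamma_1\to\cdots$, where each $\Gamma_n$ is finitely generated, perfect and has a marking. We also construct odd maps $\psi_n\colon\Gamma_n\to B$ of defect at most $1$, each with values in a finite-dimensional subspace. Let $\Gamma_0$ be given by Lemma~\ref{lem:start}, and let $\psi_0=0$. We view each $\psi_n$ also as a function on $\Gamma_0$.

At each step we pass to an enlargement $(M,\psi_M)$ of $(\Gamma_n,\psi_n)$, chosen to perform one task from the following list.
\begin{enumerate}[(1)]
\item \emph{One task for each $v$ in a countable dense subset of $B$.} Let $M=\Gamma_n*\gen s$, with $s$ of infinite order. Let $\psi_M$ be pulled back from the map $(g,s^k)\mapsto\psi_n(g)+kv$ on $\Gamma_n\times\gen s$. Thus $\psi_M(s)=v$.
\item \emph{One task for each $g\in\Gamma_0$.} If $g$ has infinite order in $\Gamma_n$, apply Lemma~\ref{lem:cl} to it. Otherwise let $M=\Gamma_n$.
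\item \emph{One task for each $i$ and each $z\in H_2(\Gamma_i;\Q)$.} At a step $n\ge i$, apply Proposition~\ref{prop:kill} to the image of $z$ in $H_2(\Gamma_n;\Q)$.
\end{enumerate}
Each group $\Gamma_i$ adds countably many tasks, so a diagonal enumeration ensures that every task is performed at some step.

We also choose finite sets $F_0\subseteq F_1\subseteq\cdots$ exhausting $\Gamma_0$, with $F_n$ fixed before step $n$. By (R1), the marking $(a,b)$ of $\Gamma_n$ is a marking of $M$. Apply Proposition~\ref{prop:fill} successively to the elements of a finite generating set of $M$. Each time, take for $F$ the image of $F_n$, together with that of $s$ in case (1). We obtain a marked quotient $\Gamma_{n+1}$ of $M$ that is generated by the images of $a$ and $b$, so $\Gamma_n$ surjects onto it. It carries an odd quasimorphism that agrees with $\psi_M$ on $F$ and has defect at most $1+\varepsilon$, where $\varepsilon>0$ is as small as we wish. Let $\psi_{n+1}$ be this quasimorphism divided by $1+\varepsilon$. For small $\varepsilon$ we have
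\[
\norm{\psi_{n+1}(g)-\psi_n(g)}\le2^{-n-1}\quad\text{for all }g\in F_n,
\]
and, in case (1), $\norm{\psi_{n+1}(\bar s)-v}\le2^{-n-1}$. In case (1) we also put a preimage of $\bar s$ into $F_{n+1}$. In case (2) we arrange beforehand that $g\in F_n$.

Let $\Gamma$ be the direct limit of the groups $\Gamma_n$. It is a finitely generated perfect quotient of $G$. The maps $\psi_n$ converge pointwise on $\Gamma_0$, and the limit descends to an odd map $\psi\colon\Gamma\to B$ with $D(\psi)\le1$. On $F_n$ it differs from $\psi_n$ by at most $2^{-n}$.

It remains to check the hypotheses of Lemma~\ref{lem:criterion}. The tasks (1) give (i). The tasks (2) give (ii), because homomorphisms do not increase commutator length and torsion elements have zero $\scl$. The tasks (3) give (iii), because homology commutes with direct limits. Hence $\Hb(\Gamma)\cong B^*$ isometrically, and $H^2(\Gamma)=0$ by (iii).
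\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B$ be a separable Banach space. Applying Theorem~\ref{thm:quotient} to an acylindrically hyperbolic quotient of $G$, we get an epimorphism $p\colon G\to\Gamma$ with $\Hb(\Gamma)=\EH(\Gamma)\cong B^*$. By Theorem~\ref{thm:split}, $p^*\Hb(\Gamma)$ is an $\ell^1$-summand of $\Hb(G)$ isometric to $B^*$. It is contained in $\EH(G)$, so it is an $\ell^1$-summand of that subspace too.

Both $\Hb(G)$ and $\EH(G)$ are duals of separable Banach spaces, as noted in Subsection~\ref{sub:qm}. By Lemma~\ref{lem:universal}, both are isometric to $\U$. Finally, Lemma~\ref{lem:defect} shows that $q\mapsto2[\delta q]$ is an isometry from $Q_h(G)/\Hom(G,\R)$ onto $\EH(G)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isom}]
By Theorem~\ref{thm:main}, the group in question is the isometry group of $\U$. Isometries of an $\ell^1$-summand extend by the identity on its complement. The atomic measures form an $\ell^1$-summand $\ell^1([0,1])$ of $C([0,1])^*$, so the isometry group of $\U$ contains the symmetric group of $[0,1]$. Its cardinality thus exceeds the continuum, while that of $\Out(G)$ does not.
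\end{proof}

\section{Concluding thoughts}

The isometries in Theorem~\ref{thm:main} come from a Cantor--Bernstein argument, which pays no attention to the weak-$*$ topologies or to the action of $\Out(G)$. In particular, the theorem does not say that stable commutator length is the same in all acylindrically hyperbolic groups. It does allow us to view the actions studied in \cite{MSV} as actions on one and the same space, and so to compare them.

\begin{problem}
For which acylindrically hyperbolic groups $G$ and $G'$ are the images of $\Out(G)$ and $\Out(G')$ conjugate in the isometry group of $\U$?
\end{problem}

Our proof of Theorem~\ref{thm:split} is specific to degree two, where a class becomes a $1$-cocycle on the Furstenberg boundary. On the other hand, inflation is an isometric embedding in all degrees \cite{MZ}.

\begin{problem}
For $n\ge3$, do all countable acylindrically hyperbolic groups have isometric reduced bounded cohomology in degree $n$?
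\end{problem}

\begin{thebibliography}{99}

\bibitem{Ba} C. Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. 37 (1991).

\bibitem{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).

\bibitem{BF} M. Bestvina, K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem{BW} M. Boileau, S. Wang, \emph{Non-zero degree maps and surface bundles over $S^1$}, J. Differential Geom. 43 (1996).

\bibitem{BKKO} E. Breuillard, M. Kalantar, M. Kennedy, N. Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES 126 (2017).

\bibitem{Br} R. Brooks, \emph{Some remarks on bounded cohomology}, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97, 1981.

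\bibitem{BBFIPP} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini, M. B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. 6 (2014).

\bibitem{Ca} D. Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem{CM} M. Clay, J. Mangahas, \emph{Hyperbolic quotients of projection complexes}, Groups Geom. Dyn. 16 (2022).

\bibitem{DGO} F. Dahmani, V. Guirardel, D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017), no. 1156.

\bibitem{DHS} F. Dahmani, M. Hagen, A. Sisto, \emph{Dehn filling Dehn twists}, Proc. Roy. Soc. Edinburgh Sect. A 151 (2021).

\bibitem{Hu} M. Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. 10 (2016).

\bibitem{HO} M. Hull, D. Osin, \emph{Induced quasicocycles on groups with hyperbolically embedded subgroups}, Algebr. Geom. Topol. 13 (2013).

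\bibitem{Jo} W. B. Johnson, \emph{A complementary universal conjugate Banach space and its relation to the approximation problem}, Israel J. Math. 13 (1972).

\bibitem{KK} M. Kalantar, M. Kennedy, \emph{Boundaries of reduced $C^*$-algebras of discrete groups}, J. Reine Angew. Math. 727 (2017).

\bibitem{KKMMM} M. Kawasaki, M. Kimura, S. Maruyama, T. Matsushita, M. Mimura, \emph{The space of non-extendable quasimorphisms}, Algebr. Geom. Topol. 25 (2025).

\bibitem{KKMM} M. Kawasaki, M. Kimura, T. Matsushita, M. Mimura, \emph{Bavard's duality theorem for mixed commutator length}, Enseign. Math. 68 (2022).

\bibitem{MM} S. Matsumoto, S. Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. 94 (1985).

\bibitem{MO} A. Minasyan, D. Osin, \emph{Acylindrically hyperbolic groups with exotic properties}, J. Algebra 522 (2019).

\bibitem{MSV} A. Minasyan, A. Sisto, F. Vigolo, \emph{On automorphisms, quasimorphisms, and coarse automorphisms of acylindrically hyperbolic groups}, arXiv:2509.04238.

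\bibitem{Mo} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem{MZ} N. Monod, Z. Zhou, \emph{Johnson's dimension problem, bounded cohomology of free groups, and a convex splitting}, arXiv:2612.34396.

\bibitem{My} R. Myers, \emph{Excellent $1$-manifolds in compact $3$-manifolds}, Topology Appl. 49 (1993).

\bibitem{O1} D. Osin, \emph{Relative Dehn functions of amalgamated products and HNN-extensions}, Contemp. Math. 394 (2006).

\bibitem{O2} D. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem{O3} D. Osin, \emph{Small cancellations over relatively hyperbolic groups and embedding theorems}, Ann. of Math. 172 (2010).

\bibitem{Ro} P. Rolli, \emph{Split quasicocycles}, arXiv:1305.0095.

\end{thebibliography}

\end{document}
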